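\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mp}{\mathcal{M}_p}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Exp}{Exp}

\begin{document}

\title[Idempotent multipliers on compact symmetric spaces]
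{Idempotent Fourier multipliers and complemented subspaces on compact
symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The idempotent Fourier multipliers of $L^p$, or equivalently the complemented
invariant subspaces of $L^p$, are determined on every symmetric space of
compact type and for every $1\leq p<\infty$, $p\neq 2$. They do not depend on
$p$. On an irreducible space each of them is a finite rank perturbation of a
projection given by characters of the centre. We deduce this from a general
property of $L^p$-multipliers: their symbols oscillate slowly at infinity,
also along the walls of the Weyl chamber. As an application we show that a
closed two-sided ideal of $L^p$ on a compact connected semisimple Lie group
is complemented exactly when it is generated by a central idempotent measure.
For a general compact symmetric space the classification is reduced to that
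on the torus.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=G/K$ be a compact symmetric space, endowed with its invariant
probability measure $dx$. The space $L^2(M)$ is a direct sum of finite
dimensional, pairwise inequivalent irreducible subspaces $H_\lambda$,
$\lambda\in\Lambda$. An operator commuting with $G$ acts on each $H_\lambda$
by a scalar $m(\lambda)$, and we write $m\in\Mp(M)$ if it is bounded on
$L^p(M)$. Every closed invariant subspace of $L^p(M)$, $1\leq p<\infty$, is
the closed span $L^p_E$ of the spaces $H_\lambda$ with $\lambda$ in some set
$E\subset\Lambda$. By an averaging argument of Rudin \cite{Rudin}, this
subspace is complemented if and only if $\one_E\in\Mp(M)$. The subject of
this paper is the \emph{idempotent problem}, which asks for a description of
these sets $E$. The two main examples are the sphere, where the $H_\lambda$
are the spaces of spherical harmonics, and a compact Lie group, where the
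$L^p_E$ are the closed two-sided ideals for convolution.

For $p=1$ the problem concerns idempotent measures. It was solved by Cohen
\cite{Cohen} on abelian groups. Central idempotent measures on compact Lie
groups were described by Ragozin \cite{Rag1} and Rider \cite{Rider}, and
zonal measures on isotropy irreducible spaces were analysed by Ragozin
\cite{Rag2}. For $1<p<\infty$ the abelian case is very different. On the
circle, the theorems of Riesz and of Littlewood and Paley already provide
uncountably many idempotent multipliers, and no classification is known. We
refer to Rosenthal \cite{Ros} for the complementation problem in this setting,
and to Lebedev and Olevskii \cite{LO} for a necessary condition on $\R^n$.
Idempotents with smooth boundary on the group von Neumann algebra of a Lie
group, which is the dual setting to ours, have been studied in \cite{PST}.

On curved spaces the known results for $1<p<\infty$ are of two kinds.
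Transference to Euclidean space, combined with Fefferman's theorem on the
ball multiplier \cite{Fef}, shows for all $p\neq2$ that the usual partial sum
projections are not uniformly bounded, see \cite{BC}, \cite{Clerc},
\cite{ST}, \cite{KST}. This approach concerns dilates of a fixed region.
Estimates for norms of characters, as in \cite{Dooley} and \cite{GST}, apply
to irregular sets, but require $p$ to stay away from $2$. Such a restriction
is natural when one tests only on central or zonal functions: by Pollard's
theorem \cite{Pollard}, the partial sums of zonal functions on $\mathbb S^n$
are uniformly bounded for $\frac{2n}{n+1}<p<\frac{2n}{n-1}$. To our knowledge
the idempotent problem for $p$ near $2$ has remained open, even on
$\mathbb S^2$ and on ${\rm SU}(2)$.

Here we solve it on all symmetric spaces of compact type. To formulate the
answer, suppose that $M$ is irreducible and simply connected, and let $Z$ be
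the finite group of diffeomorphisms of $M$ commuting with $G$. It acts on
$H_\lambda$ by a character $\chi_\lambda$, and this divides $\Lambda$ into
finitely many classes $\Lambda_\chi=\{\lambda:\chi_\lambda=\chi\}$. For
$1\leq p<\infty$, $p\neq2$, we prove in Theorem \ref{THM:idem} that
\begin{equation}\label{EQ:intro1}
\one_E\in\Mp(M)\Longleftrightarrow
E \textrm{ is a union of classes } \Lambda_\chi, \textrm{ up to a finite set.}
\end{equation}
Thus, up to finite dimensions, the only complemented rotation invariant
subspaces of $L^p(\mathbb S^n)$, $n\geq2$, are the zero space, the even
functions, the odd functions and the whole space. In Theorem
\ref{THM:general} we treat reducible spaces. It shows that all idempotent
multipliers on a compact symmetric space which do not come from measures are
due to its flat factor.

The equivalence \eqref{EQ:intro1} is a consequence of a necessary condition
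for arbitrary multipliers, given in Theorem \ref{THM:slow}. If
$\eta\in\Lambda$ and $\chi_\eta$ is trivial, then
\begin{equation}\label{EQ:intro2}
m\in\Mp(M)\Longrightarrow
\lim_{|\lambda|\to\infty}\big(m(\lambda+\eta)-m(\lambda)\big)=0,
\end{equation}
uniformly on bounded subsets of $\Mp(M)$. No regularity of $m$ is assumed,
and $\lambda$ may tend to infinity along a wall of the Weyl chamber. The
latter point is essential for \eqref{EQ:intro1} in higher rank, since $E$ may
be contained in a wall.

To prove \eqref{EQ:intro2} we apply the multiplier to products of highest
weight vectors, which concentrate on an orbit $Y\subset M$ of the centraliser
of a torus. In the limit we obtain an operator on $L^2(Y)$. Translating $Y$
by elements of $G$, we show that this operator satisfies a family of weighted
$L^p$-inequalities, and a Besicovitch set then forces it to be local. The use
of square functions together with Besicovitch sets is the idea of Fefferman's
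proof and of the lemma of Y.~Meyer contained in it, see \cite{Fef}. In our
situation the tubes are replaced by submanifolds of arbitrary dimension and
codimension, and the limiting operator is not known in advance.

The material is arranged as follows. Section \ref{SEC:Bes} contains the
Besicovitch construction, for a general pair of linear projections. In
Section \ref{SEC:Fourier} we set up the Fourier analysis on $M$ and describe
the concentration of highest weight vectors. In Section \ref{SEC:limits} we
study limits of multipliers and prove \eqref{EQ:intro2}. Section
\ref{SEC:idem} is devoted to idempotents and to multipliers with bounded
powers. Reducible spaces and compact Lie groups are discussed in Section
\ref{SEC:groups}.

We write $\N_0$ for the set of non-negative integers and $\one_E$ for the
indicator function of $E$. Function spaces are complex, and the action of $G$
on functions is $(g\cdot f)(x)=f(g^{-1}x)$.

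\section{Besicovitch sets for families of projections}\label{SEC:Bes}

In this section $V$ is a finite dimensional Euclidean space and $d\geq1$. If
$\pi:V\to\R^d$ is linear and surjective and $\varrho\in C_c^\infty(V)$ is a
probability density, we denote by $\pi_*\varrho$ the density of the image of
$\varrho\,dX$ under $\pi$. The following statement says that one can compress
all projections near a given one while keeping all projections near another
one spread out.

\begin{thm}\label{THM:Bes}
Let $\pi_0,\pi_1:V\to\R^d$ be surjective linear maps with different kernels.
Then there are neighbourhoods $\mathcal U_0$ of $\pi_0$ and $\mathcal U_1$ of
$\pi_1$, consisting of surjective maps, and a constant $C_0$, such that for
every $N\in\N$ some probability density $\varrho_N\in C_c^\infty(V)$
satisfies
\begin{itemize}
\item[(A)] $\|\pi_*\varrho_N\|_{L^\infty}\leq C_0$ for all
$\pi\in\mathcal U_0$;
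\item[(B)] $|\supp\pi_*\varrho_N|\leq C_0/N$ for all $\pi\in\mathcal U_1$.
\end{itemize}
\end{thm}

By H\"older's inequality, for $1<q<\infty$ these properties give
\begin{equation}\label{EQ:Bes}
\|\pi_*\varrho_N\|_{L^q}^q\leq C_0^{q-1}\ \textrm{ on }\mathcal U_0,\qquad
\|\pi_*\varrho_N\|_{L^q}^q\geq (N/C_0)^{q-1}\ \textrm{ on }\mathcal U_1.
\end{equation}
Null sets containing families of surfaces have been constructed in great
generality by Wisewell \cite{Wise}. Since we also need (A), we reduce the
theorem to the plane, where we use the dyadic form of the Perron tree as in
Keich \cite{Keich}. We put $\wp_t(b,s)=b-ts$.

\begin{lem}\label{LEM:plane}
For every $N\in\N$ there is a compactly supported probability measure $\tau$
on $\R\times[0,1]$ with the following properties. For $3\leq t\leq4$, the
image of $\tau$ under $\wp_t$ has a density bounded by $1$. For
$0\leq t\leq1$, the $4^{-N}$-neighbourhood of the support of this image has
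measure at most $4/N$.
\end{lem}

\begin{proof}
Let $\delta=4^{-N}$ and $t_j=j/N$ for $1\leq j\leq 2N$. For
$\epsilon\in\{0,1\}^{2N}$ we set
\[
s_\epsilon=\sum_j\epsilon_j2^{-j},\qquad
b_\epsilon=\sum_j\epsilon_j2^{-j}t_j,
\]
and we let $\tau$ be the average over $\epsilon$ of the uniform probability
measures on the segments $[b_\epsilon,b_\epsilon+\delta]\times\{s_\epsilon\}$.
Under $\wp_t$ such a segment goes to an interval of length $\delta$ and mass
$\delta$, with left endpoint $\sum_j\epsilon_jc_j$, where
$c_j=2^{-j}(t_j-t)$.

If $t\geq3$ then $|c_j|\geq2|c_{j+1}|$ and $|c_{2N}|\geq\delta$. Hence
$|c_j|-\sum_{i>j}|c_i|\geq\delta$ for every $j$, so that the intervals have
disjoint interiors. This proves the first property.

If $0\leq t\leq1$, choose $1\leq i\leq N$ with $|t-t_i|\leq1/N$. Then
\[
\sum_{j\geq i}|c_j|\leq\frac1N\sum_{j\geq i}2^{-j}(j-i+1)\leq
\frac{4\cdot2^{-i}}N,\qquad \delta\leq\frac{2^{-i}}N .
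\]
The digits $\epsilon_1,\ldots,\epsilon_{i-1}$ take $2^{i-1}$ values. So the
$\delta$-neighbourhood of the support is covered by $2^{i-1}$ intervals of
length $7\cdot2^{-i}/N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:Bes}]
The two kernels have the same dimension, so we can pick
$w_0\in\ker\pi_0\setminus\ker\pi_1$ and $w_1\in\ker\pi_1\setminus\ker\pi_0$.
For $r_1,\ldots,r_{d-1}\in V$ let
\[
D_\pi(X)=\det(\pi X,\pi r_1,\ldots,\pi r_{d-1}).
\]
Both $D_{\pi_0}(w_1)$ and $D_{\pi_1}(w_0)$ are non-zero polynomials in the
$r_i$, and we fix the $r_i$ so that neither vanishes. Then $D_{\pi_0}$ and
$D_{\pi_1}$ are linearly independent on the plane spanned by $w_0,w_1$.
Therefore this plane has a basis $e,e'$ for which
\[
D_{\pi_0}(be+se')=\wp_{7/2}(b,s),\qquad D_{\pi_1}(be+se')=\wp_{1/2}(b,s).
\]
Let $A_\pi$ be the matrix with columns $\pi e,\pi r_1,\ldots,\pi r_{d-1}$. It
has determinant $1$ at $\pi_0$ and at $\pi_1$. Near these two maps we can
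write $A_\pi^{-1}\pi e'=(-t_\pi,\xi_\pi)\in\R\times\R^{d-1}$, and Cramer's
rule gives $t_{\pi_0}=7/2$ and $t_{\pi_1}=1/2$. We choose bounded
neighbourhoods $\mathcal U_0,\mathcal U_1$ on which $A_\pi^{-1}$ is bounded,
and on which $t_\pi\in[3,4]$ and $t_\pi\in[0,1]$, respectively.

Let $\tau'$ be the distribution of $X=be+se'+\sum_iu_ir_i$, where $(b,s)$ has
the distribution $\tau$ of Lemma \ref{LEM:plane}, and $u$ is independent of
it and uniform on $[0,1]^{d-1}$. We have
\[
A_\pi^{-1}\pi X=\big(\wp_{t_\pi}(b,s),\,u+s\xi_\pi\big).
\]
Given $(b,s)$, the second component is uniform on a unit cube which lies in
a bounded set independent of $N$ and $\pi$. Consequently, for
$\pi\in\mathcal U_0$ the vector $A_\pi^{-1}\pi X$ has a density bounded by
$1$. For $\pi\in\mathcal U_1$ the $4^{-N}$-neighbourhood of its support has
measure $O(1/N)$. We obtain $\varrho_N$ by convolving $\tau'$ with a smooth
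probability density supported in a sufficiently small ball.
\end{proof}

\section{Fourier analysis on compact symmetric spaces}\label{SEC:Fourier}

Until the end of Section \ref{SEC:idem}, $M=G/K$ is a simply connected
irreducible symmetric space of compact type. Thus $G$ is a compact, simply
connected semisimple Lie group, $K$ is the connected group of fixed points of
an involution $\theta\neq{\rm id}$, and the Lie algebra $\fg$ has no
$\theta$-stable ideals other than $0$ and $\fg$. We write $o$ for the base
point and $\fg=\fk\oplus\fp$ for the decomposition into the $\pm1$
eigenspaces of $\theta$. The inner product on $\fg$ is the negative of the
Killing form.

Let $\fa\subset\fp$ be maximal abelian and let $\mathsf T$ be a maximal torus
with Lie algebra $\ft=\fa\oplus(\ft\cap\fk)$. A weight $\lambda\in\ft$
corresponds to the character $\exp H\mapsto e^{i\langle\lambda,H\rangle}$. We
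order the roots and the restricted roots compatibly, so that the closed
positive chambers satisfy $\fa^+=\fa\cap\ft^+$. We denote by
$\fb\subset\fg_\C$ the corresponding Borel subalgebra. The following standard
facts will be used, see \cite[Chapters V--VII]{Hel1},
\cite[Chapter V, \S4]{Hel2} and \cite[Theorem 12.3.13]{GW}.
\begin{itemize}
\item[(F1)] (Cartan--Helgason theorem.) We have
$L^2(M)=\bigoplus_{\lambda\in\Lambda}H_\lambda$, where $H_\lambda$ is
irreducible with highest weight $\lambda$ and contains exactly one line of
$K$-fixed vectors. The set $\Lambda$ consists of the dominant weights whose
character is trivial on $\mathsf T\cap K$. Moreover,
$\Lambda=\N_0\omega_1+\cdots+\N_0\omega_r$, where $\omega_1,\ldots,\omega_r$
is a basis of $\fa$ spanning the edges of $\fa^+$.
\item[(F2)] Every element of $\fp$ is conjugate under $K$ to an element of
$\fa^+$.
\item[(F3)] The root spaces of the roots vanishing on $\fa$ lie in $\fk_\C$.
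On the remaining roots, $\theta$ interchanges positive and negative ones.
\item[(F4)] The group $Z\simeq N_G(K)/K$ of diffeomorphisms of $M$ commuting
with $G$ is finite. Two points have the same isotropy group if and only if
they lie in the same $Z$-orbit.
\end{itemize}

\begin{lem}\label{LEM:hw}
Let $L$ be the centraliser in $G$ of an element of $\fa$, and let $u\neq0$ be
a highest weight vector of a finite dimensional $L$-invariant space of smooth
functions on $L\cdot o$. Then $u(o)\neq0$, and the weight of $u$ is trivial
on $\mathsf T\cap K$. Two such vectors with the same weight are proportional.
\end{lem}

\begin{proof}
The group $L$ is connected and $\theta$-stable, and it contains $\mathsf T$.
Writing a negative root vector $X$ as $(X+\theta X)-\theta X$, we get from
(F3) that $\fl_\C=(\fl\cap\fk)_\C+(\fl_\C\cap\fb)$. By the
Poincar\'e--Birkhoff--Witt theorem, the module $W$ generated by $u$ equals
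$\C u+(\fl\cap\fk)W$. Functions in $(\fl\cap\fk)W$ vanish at $o$. So if
$u(o)=0$ then all translates of $u$ vanish at $o$, which is impossible. The
second assertion follows because $\mathsf T\cap K$ fixes $o$. For the third,
consider a linear combination vanishing at $o$.
\end{proof}

Taking $L=G$, we can normalise the highest weight vector
$\psi_\lambda\in H_\lambda$ by $\psi_\lambda(o)=1$. A product of highest
weight vectors is again a highest weight vector, so that
\begin{equation}\label{EQ:product}
\psi_\lambda\psi_\mu=\psi_{\lambda+\mu}.
\end{equation}
By Schur's lemma, $f(zx)=\chi_\lambda(z)f(x)$ for $f\in H_\lambda$ and
$z\in Z$, where $\chi_\lambda$ is a character of $Z$. From
\eqref{EQ:product} we get $\chi_{\lambda+\mu}=\chi_\lambda\chi_\mu$. We set
\[
\Lambda_\chi=\{\lambda\in\Lambda:\chi_\lambda=\chi\},
\]
and we write $\Lambda_{\rm triv}$ for the class of the trivial character.

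Let $d_\lambda=\dim H_\lambda$. The next lemma expresses the monotonicity of
Harish-Chandra's $c$-function, and we include the classical argument.

\begin{lem}\label{LEM:norm}
For $\lambda,\mu\in\Lambda$ we have
$d_{\lambda+\mu}\|\psi_{\lambda+\mu}\|_{L^2}^2\geq
d_\lambda\|\psi_\lambda\|_{L^2}^2$.
\end{lem}

\begin{proof}
Let $v=\psi_\lambda/\|\psi_\lambda\|_{L^2}$ and let $e\in H_\lambda$ be a
$K$-fixed unit vector. Evaluation at $o$ is a $K$-invariant functional on
$H_\lambda$ of norm $d_\lambda^{1/2}$. Hence
\[
\gamma_\lambda:=|(v,e)|^2=\big(d_\lambda\|\psi_\lambda\|_{L^2}^2\big)^{-1},
\]
and we must show that $\gamma_{\lambda+\mu}\leq\gamma_\lambda$.

We extend the representation to $G_\C$. An element $g$ of the dual group
$K\exp(i\fp)$ has the Iwasawa decomposition $g=k\exp(-iH(g))n$, where
$k\in K$, $H(g)\in\fa$, and $n$ fixes all highest weight vectors. Therefore
\[
\|gv\|=e^{\langle\lambda,H(g)\rangle},\qquad
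(gv,e)=e^{\langle\lambda,H(g)\rangle}(v,e).
\]
Fix $H_*$ in the interior of $\fa^+$ and put $a_t=\exp(-itH_*)$, $t>0$. The
operator $e^{-t\langle\lambda,H_*\rangle}a_t$ on $H_\lambda$ has norm one. As
$t\to\infty$ it tends to the orthogonal projection onto $\C v$, because the
roots vanishing on $\fa$ are orthogonal to $\lambda$. Since
$\int_Kkv\,dk=(v,e)e$ and $(v,e)\neq0$, we obtain
\[
\gamma_\lambda=\lim_{t\to\infty}e^{-t\langle\lambda,H_*\rangle}(a_te,e)
=\lim_{t\to\infty}\int_Ke^{\langle\lambda,H(a_tk)-tH_*\rangle}\,dk .
\]
The norm bound, applied to $H_\mu$, gives
$\langle\mu,H(a_tk)-tH_*\rangle\leq0$. So the integrand does not increase
when $\lambda$ is replaced by $\lambda+\mu$.
\end{proof}

We now fix a non-empty set $I\subset\{1,\ldots,r\}$ and introduce
\begin{equation}\label{EQ:Y}
\kappa=\sum_{i\in I}\omega_i,\qquad L=\{g\in G:\Ad(g)\kappa=\kappa\},\qquad
Y=L\cdot o .
\end{equation}
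We let $\sigma$ be the $L$-invariant probability measure on $Y$. For example,
if $M$ is a sphere then $\psi_\lambda$ is a power of $x_1+ix_2$ and $Y$ is a
great circle.

\begin{lem}\label{LEM:conc}
Let $\beta=\sum_{i\in I}b_i\omega_i$ with $b_i\in\N_0$. Then $\psi_\beta$ is
an eigenfunction for the action of $L$, and $|\psi_\beta|=1$ on $Y$. Moreover,
the probability measures
\[
\sigma_\beta=\|\psi_\beta\|_{L^2}^{-2}\,|\psi_\beta|^2dx
\]
converge weakly to $\sigma$ as $\min_{i\in I}b_i\to\infty$.
\end{lem}

\begin{proof}
The roots of $L$ are the roots orthogonal to $\kappa$. Since the $\omega_i$
are dominant, such roots are orthogonal to $\omega_i$ for all $i\in I$, and
hence to $\beta$. So all root vectors of $\fl_\C$ annihilate $\psi_\beta$,
which proves the first assertion.

Next we claim that $|\psi_\kappa|<1$ outside $Y$. Let $x=g\cdot o$ be a point
of maximum of $|\psi_\kappa|$. The linear functional
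$\Phi(X)=(X\psi_\kappa)(x)/\psi_\kappa(x)$ is then purely imaginary on $\fg$.
Its complex linear extension vanishes on the positive root spaces, and so, by
conjugation, on the negative ones. On $\ft$ it equals
$i\langle\kappa,\cdot\rangle$. Thus $\Phi=i\langle\kappa,\cdot\rangle$ on all
of $\fg$. On the other hand, $\Phi$ vanishes on the isotropy algebra
$\Ad(g)\fk$ of $x$, so that $\Ad(g^{-1})\kappa\in\fp$. By (F2) there is
$k\in K$ with $\Ad((gk)^{-1})\kappa\in\fa^+\subset\ft^+$. An adjoint orbit
meets $\ft^+$ only once. Therefore $gk\in L$ and $x\in Y$, and the claim
follows.

By \eqref{EQ:product}, Lemma \ref{LEM:norm} and Weyl's dimension formula,
\[
\int_M|\psi_\kappa|^2d\sigma_\beta\geq\frac{d_\beta}{d_{\beta+\kappa}}
=\prod_{\alpha>0}\frac{\langle\beta+\rho,\alpha\rangle}
{\langle\beta+\kappa+\rho,\alpha\rangle},
\]
where $\rho$ is half the sum of the positive roots. The product tends to $1$,
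since $\langle\beta,\alpha\rangle\geq(\min_Ib_i)\langle\kappa,\alpha\rangle$.
So every weak limit point of $\sigma_\beta$ is carried by $Y$. It is also
$L$-invariant, and hence it equals $\sigma$.
\end{proof}

The Fourier analysis on $Y$ is indexed by the set
\[
\Lambda^I=\Big\{\sum_{i=1}^r\nu_i\omega_i:\ \nu_i\in\Z,\textrm{ and }
\nu_i\geq0\textrm{ for }i\notin I\Big\}.
\]
For $\nu\in\Lambda^I$ we take $j\in\N_0$ with $\nu+j\kappa\in\Lambda$ and
define $u_\nu=\psi_{\nu+j\kappa}/\psi_\kappa^j$ on $Y$. By
\eqref{EQ:product} this does not depend on $j$, and
$u_\nu u_{\nu'}=u_{\nu+\nu'}$. Let $B_\nu$ be the span of the $L$-translates
of $u_\nu$.

\begin{lem}\label{LEM:Y}
We have the orthogonal decomposition
$L^2(Y)=\bigoplus_{\nu\in\Lambda^I}B_\nu$.
\end{lem}

\begin{proof}
The function $u_\nu$ is a highest weight vector for $L$ of weight $\nu$. So
the $B_\nu$ are irreducible and inequivalent, and therefore orthogonal.
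Conversely, let $u$ be a highest weight vector of an irreducible subspace of
$L^2(Y)$, with weight $\nu$. Then $\langle\nu,\alpha\rangle\geq0$ for the
positive roots $\alpha$ of $L$, while $\langle\kappa,\alpha\rangle>0$ for all
other positive roots of $G$. Hence $\nu+j\kappa$ is dominant for large $j$.
By Lemma \ref{LEM:hw} and (F1) it belongs to $\Lambda$. Thus
$\nu\in\Lambda^I$, and $u$ is a multiple of $u_\nu$ by Lemma \ref{LEM:hw}.
\end{proof}

For $y\in Y$ let $N_y$ be the normal space to $Y$ at $y$. We denote by
\[
\pi_y:\fg\to N_y
\]
the map which sends $X$ to the normal component of
$\frac{d}{dt}\exp(tX)y|_{t=0}$. It is surjective because $G$ acts
transitively. The irreducibility of $M$ enters only through the following
lemma.

\begin{lem}\label{LEM:kernel}
The codimension of $Y$ is positive. If $y,y'\in Y$ and
$\ker\pi_y=\ker\pi_{y'}$, then $y'\in Zy$.
\end{lem}

\begin{proof}
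For $y=l\cdot o$, $l\in L$, let $\theta_y=\Ad(l)\theta\Ad(l^{-1})$, and let
$\fk_y$ and $\fp_y$ be its eigenspaces. The involution $\theta_y$ preserves
$\fl$ and $\fl^\perp$. We have $\ker\pi_y=\fl+\fk_y$, so that
\[
(\ker\pi_y)^\perp=\fl^\perp\cap\fp_y .
\]
The space $\fl^\perp$ is non-zero since $\fg$ has trivial centre. The map
$\ad\kappa$ is injective on it and interchanges $\fl^\perp\cap\fk$ and
$\fl^\perp\cap\fp$. Hence $\fl^\perp\cap\fp\neq0$, which is the first
assertion.

If the kernels agree then $\theta_y=\theta_{y'}$ on $\fl^\perp$. The
subalgebra generated by $\fl^\perp$ is normalised by $\fl$ and by
$\fl^\perp$. So it is a non-zero $\theta$-stable ideal, and it equals $\fg$.
Consequently $\theta_y=\theta_{y'}$, the points $y$ and $y'$ have the same
isotropy group, and (F4) applies.
\end{proof}

\section{Fourier multipliers and their limits at infinity}\label{SEC:limits}

For $m:\Lambda\to\C$ let $T_m$ be the operator acting on $H_\lambda$ as
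multiplication by $m(\lambda)$. In the terminology of \cite{DR}, it is the
Fourier multiplier relative to the partition $\{H_\lambda\}$ with the scalar
symbol $m$. We write $m\in\Mp(M)$ if $T_m$ extends to a bounded operator on
$L^p(M)$, and we denote its norm by $\|m\|_{\Mp}$. Clearly
$\|m\|_{\mathcal M_2}=\sup|m|\leq\|m\|_{\Mp}$.

\begin{thm}\label{THM:slow}
Let $1\leq p<\infty$, $p\neq2$, and let $\eta\in\Lambda_{\rm triv}$. For all
$C,\varepsilon>0$ there exists $R$ such that
\[
|m(\lambda+\eta)-m(\lambda)|<\varepsilon
\]
whenever $\|m\|_{\Mp}\leq C$, $\lambda\in\Lambda$ and $|\lambda|\geq R$.
\end{thm}

\begin{rem}
The condition on $\eta$ is necessary, as is shown by the isometries
$f\mapsto f(z\,\cdot)$, $z\in Z$, with symbols $\chi_\lambda(z)$. Also, $m$
need not have a limit at infinity on any class $\Lambda_\chi$. For example,
the imaginary powers of $I-\Delta$, where $\Delta$ is the Laplace--Beltrami
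operator, are bounded on $L^p(M)$ for $1<p<\infty$, see \cite{Stein}.
\end{rem}

By interpolation with $L^2$ we have
$\|m\|_{\mathcal M_{3/2}}\leq\|m\|_{\mathcal M_1}$, and for $1<p<\infty$
duality gives $\|\overline m\|_{\mathcal M_{p'}}=\|m\|_{\Mp}$. So in the rest
of this section we assume that $2<p<\infty$, and we put $q=p/2>1$.

Before proving Theorem \ref{THM:slow} we study limits of translated
multipliers. We keep the notation \eqref{EQ:Y}. Suppose that
\begin{equation}\label{EQ:seq}
\|m_n\|_{\Mp}\leq C,\qquad
\beta_n=\sum_{i\in I}b_{n,i}\,\omega_i\in\Lambda,\qquad
\min_{i\in I}b_{n,i}\to\infty,
\end{equation}
and that the limit
\begin{equation}\label{EQ:lim}
m_\infty(\nu)=\lim_{n\to\infty}m_n(\beta_n+\nu)
\end{equation}
exists for every $\nu\in\Lambda^I$. By Lemma \ref{LEM:Y} there is a bounded
operator $S$ on $L^2(Y)$ which acts on $B_\nu$ as multiplication by
$m_\infty(\nu)$. We first show that $S$ is bounded on many weighted spaces,
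with a norm independent of the weight.

\begin{prop}\label{PROP:weight}
Let $\varrho\in C_c^\infty(\fg)$ be a probability density, and let
\[
w_\varrho(y)=\|(\pi_y)_*\varrho\|_{L^q(N_y)}^q,\qquad y\in Y.
\]
Then for all $f\in C^\infty(Y)$ we have
\begin{equation}\label{EQ:weight}
\int_Y|Sf|^p\,w_\varrho\,d\sigma\leq C^p\int_Y|f|^p\,w_\varrho\,d\sigma .
\end{equation}
\end{prop}

\begin{proof}
Let $h\geq0$ be a continuous function on $G$. For a finite measure $\mu$ on
$M$, the measure $\int_Gh(g)\,g_*\mu\,dg$ has the density
\[
(h*\mu)(x)=\int_M\mathcal K(x,x')\,d\mu(x'),\qquad
\mathcal K(g\cdot o,g'\cdot o)=\int_Kh(gkg'^{-1})\,dk .
\]
The kernel $\mathcal K$ is continuous. So weak convergence of positive
measures $\mu$ implies uniform convergence of the functions $h*\mu$.

\smallskip
\emph{Step 1.} A bounded operator on $L^p$ extends with the same norm to
$\ell^2$-valued functions. This is the Marcinkiewicz--Zygmund theorem, and it
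follows by averaging with complex Gaussian coefficients. We apply it to
multiples of finitely many translates of a function $F$ which is a finite sum
of elements of the spaces $H_\lambda$. Since $T_{m_n}$ commutes with
translations, passing to the limit in Riemann sums gives
\begin{equation}\label{EQ:MZ}
\big\|h*(|T_{m_n}F|^2dx)\big\|_{L^q(M)}\leq
C^2\big\|h*(|F|^2dx)\big\|_{L^q(M)} .
\end{equation}

\smallskip
\emph{Step 2.} Let $f=\sum_\nu f_\nu$ be a finite sum with
$f_\nu\in B_\nu$. Choose $j$ so that $\nu+j\kappa\in\Lambda$ for all $\nu$ in
the sum. As $\psi_\kappa$ is an eigenfunction for $L$, the function
$\psi_\kappa^jf_\nu$ is the restriction to $Y$ of a linear combination
$P_\nu$ of $L$-translates of $\psi_{\nu+j\kappa}$. For large $n$ we put
$\beta=\beta_n-j\kappa$. For $l\in L$, Lemma \ref{LEM:conc} and
\eqref{EQ:product} show that $\psi_\beta\,(l\cdot\psi_{\nu+j\kappa})$ is a
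multiple of $l\cdot\psi_{\beta_n+\nu}$. Hence
$\psi_\beta P_\nu\in H_{\beta_n+\nu}$. So for
\[
F_n=\frac{\psi_\beta}{\|\psi_\beta\|_{L^2}}\sum_\nu P_\nu
\qquad\textrm{we have}\qquad
T_{m_n}F_n=\frac{\psi_\beta}{\|\psi_\beta\|_{L^2}}
\sum_\nu m_n(\beta_n+\nu)P_\nu .
\]
By Lemma \ref{LEM:conc} and \eqref{EQ:lim}, the measures $|F_n|^2dx$ and
$|T_{m_n}F_n|^2dx$ converge weakly to $|f|^2\sigma$ and $|Sf|^2\sigma$,
respectively. Thus \eqref{EQ:MZ} yields
\begin{equation}\label{EQ:MZ2}
\big\|h*(|Sf|^2\sigma)\big\|_{L^q(M)}\leq
C^2\big\|h*(|f|^2\sigma)\big\|_{L^q(M)} .
\end{equation}
Both sides depend continuously on $f\in L^2(Y)$. By Lemma \ref{LEM:Y}, the
inequality \eqref{EQ:MZ2} therefore holds for all $f\in L^2(Y)$.

\smallskip
\emph{Step 3.} For small $t>0$ let $h_t$ be the density on $G$ of the image
of $\varrho\,dX$ under $X\mapsto\exp(tX)$. For $X$ near $\supp\varrho$ and
$y\in Y$ we use the normal exponential map of $Y$ to write
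\[
\exp(tX)y=\Exp_{\bar y}(tv),\qquad \bar y\in Y,\quad v\in N_{\bar y},
\]
and we set $\Psi_t(X,y)=(\bar y,v)$. The normal vector $tv$ is a smooth
function of $(t,X,y)$ which vanishes at $t=0$. So $\Psi_t(X,y)$ is jointly
smooth up to $t=0$, and
\[
\Psi_0(X,y)=(y,\pi_yX).
\]
For $0\leq a\in L^1(Y)$ let $\mu_t[a]$ be the image under $\Psi_t$ of the
measure $\varrho(X)a(y)\,dX\,d\sigma(y)$. These measures are supported in a
fixed compact subset of the normal bundle. We identify them with their
densities with respect to $d\sigma\,dv$. In particular
\begin{equation}\label{EQ:mu0}
\mu_0[a](y,v)=a(y)\,\big((\pi_y)_*\varrho\big)(v),\qquad
\|\mu_0[a]\|_{L^q}^q=\int_Ya^qw_\varrho\,d\sigma .
\end{equation}
For $t>0$, the measure $\mu_t[a]$ is $h_t*(a\sigma)\,dx$ written in the
coordinates $(\bar y,v)$. In these coordinates
$dx=c\,t^d(1+O(t))\,d\sigma\,dv$ on compact sets, where $d$ is the codimension
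of $Y$ and $c>0$ is a constant. Hence
\[
\|\mu_t[a]\|_{L^q}^q=(c\,t^d)^{q-1}(1+O(t))\,
\|h_t*(a\sigma)\|_{L^q(M)}^q ,
\]
and \eqref{EQ:MZ2} becomes
\begin{equation}\label{EQ:MZ3}
\big\|\mu_t[|Sf|^2]\big\|_{L^q}\leq
C^2(1+O(t))\big\|\mu_t[|f|^2]\big\|_{L^q}.
\end{equation}

Let now $f$ be smooth and let $t\to0$. The map $\Psi_0$ is a submersion, and
so is $\Psi_t$ near $\supp\varrho\times Y$ for small $t$. The density
$\mu_t[|f|^2]$ is obtained by integrating a smooth compactly supported
density along the fibres, and hence it converges uniformly to
$\mu_0[|f|^2]$. On the left hand side of \eqref{EQ:MZ3}, the measures
$\mu_t[|Sf|^2]$ converge weakly to $\mu_0[|Sf|^2]$, and the $L^q$-norm is
lower semicontinuous for this convergence. In view of \eqref{EQ:mu0}, we
arrive at \eqref{EQ:weight}.
\end{proof}

We now choose the weights by means of Theorem \ref{THM:Bes}.

\begin{prop}\label{PROP:local}
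The operator $S$ commutes with multiplication by the restriction to $Y$ of
any continuous $Z$-invariant function $\varphi$ on $M$.
\end{prop}

\begin{proof}
Let $y,y'\in Y$ with $y'\notin Zy$. Near these two points we identify the
normal spaces with $\R^d$ by smooth orthonormal frames. By Lemma
\ref{LEM:kernel}, Theorem \ref{THM:Bes} applies to $\pi_y$ and $\pi_{y'}$. By
\eqref{EQ:Bes} there are open sets $U\ni y$ and $U'\ni y'$ in $Y$ such that,
for all $N$,
\[
w_{\varrho_N}\leq C_0^{q-1}\ \textrm{ on }U,\qquad
w_{\varrho_N}\geq(N/C_0)^{q-1}\ \textrm{ on }U'.
\]
For $f\in C_c^\infty(U)$, Proposition \ref{PROP:weight} then gives
$\int_{U'}|Sf|^pd\sigma=O(N^{1-q})$. Letting $N\to\infty$, we see that
$Sf=0$ on $U'$. By density the same is true for all $f\in L^2(U)$.

Next, let $A,A'\subset Y$ be compact sets such that no $Z$-orbit meets both.
We cover $A\times A'$ by finitely many products $U\times U'$ as above. Then we
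split $A$ and $A'$ into finitely many Borel pieces, so small that each
product of two pieces lies in one of the sets $U\times U'$. It follows that
$\one_{A'}S\one_A=0$.

We may assume that $\varphi$ is real. For $s<t$, the preceding paragraph
applies to the subsets $\{\varphi\leq s\}$ and $\{\varphi\geq t\}$ of $Y$, in
either order. Letting $t\downarrow s$, we find that $S$ commutes with
$\one_{\{\varphi\leq s\}}$ for every $s$. Hence it commutes with $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:slow}]
If the statement fails, there are $m_n$ and $\lambda_n$ with
$\|m_n\|_{\Mp}\leq C$, $|\lambda_n|\to\infty$, and
\begin{equation}\label{EQ:contr}
|m_n(\lambda_n+\eta)-m_n(\lambda_n)|\geq\varepsilon .
\end{equation}
After passing to a subsequence, each coordinate of $\lambda_n$ in the basis
$\omega_1,\ldots,\omega_r$ is either constant or tends to infinity. Let $I$
be the non-empty set of indices of the second kind. Then
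$\lambda_n=\beta_n+\nu_0$, with $\beta_n$ as in \eqref{EQ:seq} and a fixed
$\nu_0\in\Lambda$. Since $|m_n|\leq C$, a diagonal subsequence satisfies
\eqref{EQ:lim}.

The function $\psi_\eta$ is $Z$-invariant because $\chi_\eta$ is trivial, and
its restriction to $Y$ is $u_\eta$. Proposition \ref{PROP:local} gives
\[
m_\infty(\nu_0+\eta)\,u_{\nu_0+\eta}=S(u_\eta u_{\nu_0})
=u_\eta Su_{\nu_0}=m_\infty(\nu_0)\,u_{\nu_0+\eta}.
\]
Thus $m_\infty(\nu_0+\eta)=m_\infty(\nu_0)$, which contradicts
\eqref{EQ:contr}.
\end{proof}

\section{Idempotent multipliers and complemented subspaces}\label{SEC:idem}

We can now characterise the complemented invariant subspaces of $L^p(M)$.
Recall that $L^p_E$ is the closed span in $L^p(M)$ of the spaces $H_\lambda$,
$\lambda\in E$.

\begin{thm}\label{THM:idem}
Let $M$ be a simply connected irreducible symmetric space of compact type,
let $1\leq p<\infty$, $p\neq2$, and let $E\subset\Lambda$. The following are
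equivalent:
\begin{itemize}
\item[(i)] The subspace $L^p_E$ is complemented in $L^p(M)$.
\item[(ii)] We have $\one_E\in\Mp(M)$.
\item[(iii)] The set $E$ differs by a finite set from a union of classes
$\Lambda_\chi$.
\end{itemize}
Moreover, for every $C$ there is $R=R(M,p,C)$ such that
$\|\one_E\|_{\Mp}\leq C$ implies that $\one_E$ is constant on each of the sets
$\{\lambda\in\Lambda_\chi:|\lambda|\geq R\}$.
\end{thm}

Condition (iii) does not involve $p$. So a bounded invariant projection on
one space $L^p(M)$ with $p\neq2$ is bounded on all of them, including
$L^1(M)$. The last assertion shows that only finitely many invariant
projections have norm at most $C$.

For the proof, let $\mathcal G$ be the finite set of elements of
$\Lambda_{\rm triv}$ whose coordinates in the basis
$\omega_1,\ldots,\omega_r$ do not exceed the order $|Z|$ of $Z$.

\begin{lem}\label{LEM:connect}
Suppose that $m(\lambda+\eta)=m(\lambda)$ for all $\eta\in\mathcal G$ and all
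$\lambda\in\Lambda$ with $|\lambda|\geq R$. Then $m$ is constant on each of
the sets $\{\lambda\in\Lambda_\chi:|\lambda|\geq R\}$.
\end{lem}

\begin{proof}
The weights $|Z|\omega_i$ belong to $\mathcal G$. Dividing the coordinates by
$|Z|$ with remainder, we see that every element of $\Lambda_{\rm triv}$ is a
sum of elements of $\mathcal G$. Dominant weights have non-negative inner
products, so that $|\lambda+\eta|\geq|\lambda|$. Hence the hypothesis holds
for all $\eta\in\Lambda_{\rm triv}$. If $\lambda,\lambda'\in\Lambda_\chi$
have length at least $R$, then $\eta=(|Z|-1)\lambda+\lambda'$ and
$\eta'=|Z|\lambda$ lie in $\Lambda_{\rm triv}$, and
$\lambda+\eta=\lambda'+\eta'$. Therefore $m(\lambda)=m(\lambda')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:idem}]
(i) $\Longrightarrow$ (ii). This is Rudin's argument \cite{Rudin}. If $Q$ is
a bounded projection onto $L^p_E$, then $\int_GgQg^{-1}dg$ is a bounded
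projection onto $L^p_E$ which commutes with $G$. The $H_\lambda$ are
irreducible and inequivalent, so it acts on each of them by a scalar. This
scalar is $1$ for $\lambda\in E$ and $0$ otherwise.

\smallskip
(ii) $\Longrightarrow$ (i). The operator $T_{\one_E}$ is a bounded projection
with range $L^p_E$.

\smallskip
(ii) $\Longrightarrow$ (iii). We apply Theorem \ref{THM:slow} with
$\varepsilon=1$ to each $\eta\in\mathcal G$. Since $\one_E$ takes only the
values $0$ and $1$, the hypothesis of Lemma \ref{LEM:connect} holds with some
$R$ depending only on $M$, $p$ and a bound for $\|\one_E\|_{\Mp}$. This gives
(iii), and also the last assertion of the theorem.

\smallskip
(iii) $\Longrightarrow$ (ii). The projection corresponding to $\Lambda_\chi$
is
\[
f\longmapsto\frac1{|Z|}\sum_{z\in Z}\overline{\chi(z)}\,f(z\,\cdot),
\]
and the projection onto a single $H_\lambda$ has a smooth kernel. Both are
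bounded on every $L^p(M)$.
\end{proof}

The uniformity in Theorem \ref{THM:slow} also determines the multipliers with
bounded powers.

\begin{cor}\label{COR:powers}
Let $1\leq p<\infty$, $p\neq2$, and let $m:\Lambda\to\C\setminus\{0\}$. Then
$\sup_{n\in\Z}\|m^n\|_{\Mp}<\infty$ if and only if $|m|=1$ and, outside a
finite set, $m$ is constant on each class $\Lambda_\chi$.
\end{cor}

\begin{proof}
If the powers are bounded then $|m|=1$. Theorem \ref{THM:slow}, applied to
all the $m^n$ with $\varepsilon=1$, provides $R$ with the following property.
For $\eta\in\mathcal G$ and $|\lambda|\geq R$, the number
$\zeta=m(\lambda+\eta)/m(\lambda)$ satisfies $|\zeta^n-1|<1$ for all $n$.
This forces $\zeta=1$, and Lemma \ref{LEM:connect} applies. Conversely, if $m$
has the stated form, then each $T_{m^n}$ is a combination, with unimodular
coefficients, of a fixed finite family of bounded projections.
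\end{proof}

\section{Applications to reducible spaces and compact Lie groups}
\label{SEC:groups}

We now consider a product
\begin{equation}\label{EQ:prodspace}
M=\mathbb T^n\times M_1\times\cdots\times M_s,\qquad n\geq0,
\end{equation}
where the $M_j=G_j/K_j$ are as in Section \ref{SEC:Fourier}. The group
$\mathbb T^n\times G_1\times\cdots\times G_s$ acts on $M$, and the irreducible
subspaces of $L^2(M)$ are the tensor products indexed by
$\Lambda=\Z^n\times\Lambda(M_1)\times\cdots\times\Lambda(M_s)$. We call a
subset of $\Lambda(M_j)$ \emph{elementary} if it is a single point, or a class
$\Lambda_\chi$ with finitely many points removed.

\begin{thm}\label{THM:general}
Let $M$ be as in \eqref{EQ:prodspace}, let $1\leq p<\infty$, $p\neq2$, and let
$E\subset\Lambda$. The following are equivalent:
\begin{itemize}
\item[(i)] The subspace $L^p_E$ is complemented in $L^p(M)$.
\item[(ii)] We have $\one_E\in\Mp(M)$.
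\item[(iii)] The set $E$ is a finite union of sets
$E_0\times E_1\times\cdots\times E_s$, where $\one_{E_0}\in\Mp(\mathbb T^n)$
and $E_1,\ldots,E_s$ are elementary.
\end{itemize}
In particular, if $n=0$ then the idempotent multipliers are the same for all
$1\leq p<\infty$, $p\neq2$.
\end{thm}

\begin{proof}
The equivalence of (i) and (ii) is proved as in Theorem \ref{THM:idem}.

\smallskip
(iii) $\Longrightarrow$ (ii). A bounded operator acting in one variable is
bounded on $L^p(M)$ by Fubini's theorem. It remains to note that the sets
satisfying (ii) are closed under finite intersections and finite unions.

\smallskip
(ii) $\Longrightarrow$ (iii). Let $C=\|\one_E\|_{\Mp}$. If we freeze all
coordinates of $\lambda\in\Lambda$ except one, then $\one_E$ becomes a
multiplier of norm at most $C$ on the corresponding factor. To see this, apply
$T_{\one_E}$ to $f\otimes f'$, where $f'\neq0$ is fixed in the irreducible
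subspace determined by the frozen coordinates.

For $1\leq j\leq s$ let $R_j=R(M_j,p,C)$ be given by Theorem
\ref{THM:idem}. We partition $\Lambda(M_j)$ into the single points of length
less than $R_j$ and the sets $\{\lambda\in\Lambda_\chi:|\lambda|\geq R_j\}$.
This is a finite partition into elementary sets. Since $R_j$ does not depend
on the frozen coordinates, the value of
$\one_E(\xi,\lambda_1,\ldots,\lambda_s)$ depends only on $\xi\in\Z^n$ and on
the cells $E_1,\ldots,E_s$ containing $\lambda_1,\ldots,\lambda_s$. For each
choice of cells, the resulting function of $\xi$ is an idempotent multiplier
$\one_{E_0}$ of $L^p(\mathbb T^n)$. This gives (iii).
\end{proof}

\begin{rem}\label{REM:quot}
Theorem \ref{THM:general} covers all compact connected symmetric spaces, with
invariance understood under the identity component of the isometry group.
Indeed, such a space is a quotient $M/\Gamma$ of a product
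\eqref{EQ:prodspace} by a finite group $\Gamma$ commuting with the group
action. Averaging over $\Gamma$ identifies $L^p(M/\Gamma)$ with the range of a
contractive invariant projection on $L^p(M)$. Hence an invariant subspace of
$L^p(M/\Gamma)$ is complemented there if and only if it is complemented in
$L^p(M)$.
\end{rem}

A compact connected Lie group $U$ is a symmetric space under the action of
$U\times U$. The $H_\lambda$ are then the spans of the matrix coefficients of
the irreducible representations. The multipliers are the central ones, and
the closed invariant subspaces of $L^p(U)$ are the closed two-sided ideals. If
$U$ is simple and simply connected, then $Z$ is the centre of $U$, and the
classes $\Lambda_\chi$ consist of the representations with a given central
character. So the theorems of Ragozin \cite{Rag1} and Rider \cite{Rider} on
idempotent measures extend to $L^p$ as follows.

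\begin{cor}\label{COR:groups}
Let $U$ be a compact connected semisimple Lie group and let
$1\leq p<\infty$, $p\neq2$. A closed two-sided ideal of $L^p(U)$ is
complemented if and only if it equals $\mu*L^p(U)$ for a central idempotent
measure $\mu$ on $U$. If the Lie algebra of $U$ is simple, then $\mu$ is the
sum of a measure on the centre and a finite linear combination of characters.
\end{cor}

\begin{proof}
Convolution with such a measure is a bounded projection. Conversely, suppose
that the ideal is complemented, and pass to the universal cover of $U$ as in
Remark \ref{REM:quot}. On a simple factor, the projection corresponding to an
elementary set is convolution with the sum of a measure on the centre and a
finite linear combination of characters. By Theorem \ref{THM:general} with
$n=0$, the invariant projection onto the ideal is a finite sum of tensor
products of these operators. So it is convolution with a central idempotent
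measure, and we take for $\mu$ the image of this measure in $U$.
\end{proof}

We conclude with the most familiar examples. On $\mathbb S^n$, $n\geq2$, the
group $Z$ is generated by the antipodal map. On $\mathbb{CP}^n$ and
$\mathbb{HP}^n$ with $n\geq2$, and on the Cayley plane, it is trivial.
Together with Remark \ref{REM:quot}, Theorem \ref{THM:idem} gives:

\begin{cor}\label{COR:sphere}
Let $1\leq p<\infty$, $p\neq2$, and $n\geq2$.
\begin{itemize}
\item[(i)] The spherical harmonics with degrees in $E\subset\N_0$ span a
complemented subspace of $L^p(\mathbb S^n)$ if and only if $E$ differs by a
finite set from $\emptyset$, $2\N_0$, $2\N_0+1$ or $\N_0$.
\item[(ii)] On $\mathbb{RP}^n$, $\mathbb{CP}^n$, $\mathbb{HP}^n$, the Cayley
plane, and any compact connected simple Lie group with trivial centre, every
complemented invariant subspace of $L^p$ has finite dimension or finite
codimension.
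\end{itemize}
\end{cor}

\begin{rem}
The proof of Theorem \ref{THM:slow} is by compactness and gives no explicit
value of $R$. On groups our results concern two-sided invariance, and we make
no claim about subspaces invariant under left translations only. When $M$ has
a flat factor, Theorem \ref{THM:general} reduces the problem to the torus,
where it remains open for $1<p<\infty$, $p\neq2$.
\end{rem}

\end{document}
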